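\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}^{3}}
\newcommand{\PP}{\mathbb{P}^{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sC}{{}^{*}\mathbb{C}}

\title{TOTALLY GEODESIC SURFACES IN HYPERBOLIC 3-MANIFOLDS OF BOUNDED HEEGAARD GENUS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the total area of the totally geodesic surfaces in a non-arithmetic hyperbolic 3-manifold by its volume times a constant depending only on its Heegaard genus. The surfaces may be immersed and of any topological type. The manifolds may have cusps and arbitrarily short geodesics. The proof rests on a superrigidity theorem for geometric limits, which need not be finitely generated.
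\end{abstract}

\section{Introduction}

This paper concerns the totally geodesic surfaces, of all topological types, in an orientable hyperbolic 3-manifold $M=\Gamma\backslash\HH$ of finite volume. By a \textit{totally geodesic surface} we mean the quotient of a plane in $\HH$ by its stabilizer in $\Gamma$, provided that this quotient has finite area. It is immersed in $M$, and its area is $2\pi|\chi|\geq 2\pi$. We write $\mathcal{A}(M)\in[0,\infty]$ for the sum of the areas of all these surfaces. If $M$ has cusps, its Heegaard genus is defined by splittings into two compression bodies.

For the simplest surfaces there is a linear bound. Let $V_{oct}$ denote the volume of a regular ideal octahedron.

\begin{thm}[Yoshida~\cite{Yos}]\label{thm:yoshida}
The number of embedded totally geodesic 3-punctured spheres in $M$ is at most $4\vol(M)/V_{oct}$.
\end{thm}

This comes from a classification of the ways in which 3-punctured spheres can intersect. For general surfaces, number theory enters. An arithmetic manifold has either no totally geodesic surface or infinitely many \cite{MR}, and the converse was asked by Reid and McMullen.

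\begin{thm}[Margulis--Mohammadi~\cite{MM} for closed $M$; Bader--Fisher--Miller--Stover~\cite{BFMS}]\label{thm:finite}
If $M$ is not arithmetic, then $\mathcal{A}(M)$ is finite.
\end{thm}

The proofs treat one manifold at a time and give no bound. We show that a bound of the same shape as Theorem~\ref{thm:yoshida} holds for all surfaces at once, with a constant that depends only on topology.

\begin{thm}\label{thm:main}
For every $g$ there is a constant $C(g)$ with the following property. If $M$ is a non-arithmetic orientable hyperbolic 3-manifold of finite volume and of Heegaard genus at most $g$, then
\[
\mathcal{A}(M)\leq C(g)\,\vol(M).
\]
\end{thm}

\begin{cor}\label{cor:main}
The number of totally geodesic surfaces, and the absolute value of the Euler characteristic of each of them, are bounded by a constant times the volume in each of the following classes of non-arithmetic hyperbolic 3-manifolds:
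\begin{itemize}
\item the manifolds of Heegaard genus at most $g$,
\item the surface bundles over the circle with a given fiber,
\item the complements of links with a given bridge number, and their Dehn fillings.
\end{itemize}
\end{cor}

Indeed, the Heegaard genus is bounded in each class. The linear growth in Theorem~\ref{thm:main} is optimal. A closed non-arithmetic manifold with a totally geodesic surface has a fibered finite cover \cite{Ag}. The cyclic covers dual to the fiber have bounded Heegaard genus, and the ratio $\mathcal{A}/\vol$ is unchanged under finite covers.

Quantitative forms of Theorem~\ref{thm:finite} were obtained for hybrid manifolds by Lindenstrauss and Mohammadi~\cite{LM} and by Ohm and Sanchez~\cite{OS}. Their bounds depend on the geometry of the glued pieces. Belolipetsky, Bogachev, Kolpakov and Slavich~\cite{BBKS} gave a bound linear in the volume for the subspaces fixed by finite subgroups of the commensurator. Le and Palmer~\cite{LP} determined the surfaces in infinitely many twist knot complements. Miller~\cite{Mil} recently carried the superrigidity method to certain manifolds of infinite volume. Our constant $C(g)$ is not effective, and we do not decide whether the number of surfaces is bounded by the genus alone.

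The proof is by contradiction. In Section~\ref{sec:limit} we pass from a sequence of counterexamples to a recurrent geometric limit in which the surfaces spread over almost every plane. This combines Ratner's polynomial drift \cite{Rat} with invariant random subgroups \cite{ABB}. In Section~\ref{sec:rigidity} we prove superrigidity for limits of Galois conjugates. The invariant measure on a bundle is an idea of \cite{BFMS}, and the circle-preserving boundary map is an idea of \cite{MM}. The new difficulty is that different elements of the limit group may grow at incomparable rates, so that no real absolute value survives in the limit. In Section~\ref{sec:height} we deduce from Breuillard's height gap theorem that the manifolds contain exact copies of large pieces of an arithmetic manifold. In Section~\ref{sec:final} we show that this is incompatible with bounded genus. The use of virtual fibers there follows Biringer and Souto~\cite{BiS}.

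\section{Description of the limit manifolds}\label{sec:limit}

Let $G=\SL(2,\C)$ and $H=\SL(2,\mathbb{R})$. We identify a Kleinian group with its preimage in $G$. Let $A$ be the positive diagonal subgroup, and put
\[
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad v_s=\begin{pmatrix}1&is\\0&1\end{pmatrix}\qquad(s\in\mathbb{R}).
\]
We fix a base point $o\in\HH$ and a left-invariant Riemannian distance $d$ on $G$. Let $B_r$ be the ball of radius $r$ about $1\in G$. A coset $gH$ corresponds to the oriented circle $g\widehat{\mathbb{R}}\subset S^2=\partial\HH$ and to the plane it bounds.

From now on we suppose that Theorem~\ref{thm:main} fails for a genus $g_0$. Then there are non-arithmetic manifolds $M_k=\Gamma_k\backslash\HH$ of genus at most $g_0$, with finite collections of totally geodesic surfaces of total area $\mathcal{A}_k$, such that $\mathcal{A}_k/\vol(M_k)\to\infty$. Let $\mu_k$ be the sum of the Haar measures of the cosets $gH$ that correspond to lifts of these surfaces. It is a Radon measure on $G$, invariant under $\Gamma_k$ on the left and $H$ on the right. Its mass on $\Gamma_k\backslash G$ is a fixed multiple of $\mathcal{A}_k$.

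\subsection{Sweepouts}

\begin{lem}\label{lem:sweep}
There is $a=a(g_0)$ such that for every $k$ and $\eta>0$ there are sets $\emptyset=E_0\subset E_1\subset\dots\subset E_n=M_k$ with perimeter $\Per(E_i)\leq a$ and $\vol(E_i\setminus E_{i-1})\leq\eta$.
\end{lem}
\begin{proof}
Suppose first that $M_k$ is closed. Bachman, Cooper and White~\cite{BCW} constructed a sweepout $\Sigma\times[0,1]\to M_k$ of degree one whose levels have area at most a constant $a(g_0)$. The set of points covered with degree at least one by $\Sigma\times[0,t]$ has perimeter at most $a$, and it varies continuously in $L^1$. This gives a sequence with all the required properties except nesting.

We now argue as Bienstock and Seymour~\cite{BS} do for graphs. Among such sequences of the same length, minimize first $\sum\Per(E_i)$ and then $\sum\vol(E_i)$. The bounds on $\vol(E_i\setminus E_{i-1})$ persist if we replace $E_i$ by $E_{i-1}\cup E_i$, or $E_{i-1}$ by $E_{i-1}\cap E_i$. Hence $\Per(E_{i-1}\cup E_i)\geq\Per(E_i)$. Submodularity of the perimeter gives $\Per(E_{i-1}\cap E_i)\leq\Per(E_{i-1})$. So $E_{i-1}\subset E_i$ by minimality.

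If $M_k$ has cusps, we take a limit of these sets over long Dehn fillings, whose genus is also at most $g_0$.
\end{proof}

Let $\mathcal{E}_k$ be the family of the lifts to $\HH$ of these sets for $\eta=1/k$.

\subsection{An invariant measure}

Fix $\kappa$ larger than the exponent of the volume growth of $G$. Let $\mathcal{Y}$ be the space of triples $y=(\Gamma,\mu,\mathcal{E})$ of the following kind.
\begin{itemize}
\item $\Gamma$ is a closed subgroup of $G$. We use the Chabauty topology.
\item $\mu$ is a measure on $G$, normalized so that $e^{-2\kappa d(1,\cdot)}\mu$ is a probability measure. We use the weak topology on these probability measures.
\item $\mathcal{E}$ is a closed subset of the weak-$*$ compact space of measurable functions $\HH\to[0,1]$. We use the Hausdorff topology.
\end{itemize}
The space $\mathcal{Y}$ is Polish, and its first and third factors are compact. The group $G$ acts continuously by $yg=(g^{-1}\Gamma g,\,g^{-1}\mu,\,g^{-1}\mathcal{E})$, where the translated measure is renormalized.

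Choose $g\in\Gamma_k\backslash G$ at random in proportion to $\mu_k$. Let $\Theta_k$ be the law of $y_kg$, where $y_k=(\Gamma_k,\mu_k,\mathcal{E}_k)$. It is $H$-invariant.

\begin{lem}\label{lem:count}
There is a constant $C$ such that the following hold for all $k$ and $r\leq1$.
\begin{itemize}
\item[(i)] $\E\,[1/\mu_k(gB_r)]\leq Cr^{-6}\vol(M_k)/\mathcal{A}_k$.
\item[(ii)] $\E\,[\int e^{-\kappa d(g,g')}d\mu_k(g')/\mu_k(gB_r)]\leq Cr^{-6}$.
\item[(iii)] If $g'$ is then chosen from $gB_r$ in proportion to $\mu_k$, the law of $g'$ in $\Gamma_k\backslash G$ is at most $C$ times the law of $g$.
\end{itemize}
\end{lem}
\begin{proof}
For $x\in gB_{r/2}$ we have $\mu_k(gB_r)\geq\mu_k(xB_{r/2})$. Hence, for $f\geq0$,
\[
\int\frac{f(g)}{\mu_k(gB_r)}\,d\mu_k(g)\leq\frac{1}{\vol(B_{r/2})}\int\sup_{xB_{r/2}}f\;dx .
\]
This holds on $G$ and on $\Gamma_k\backslash G$. Taking $f=1$ on the quotient gives (i). For (ii) and (iii), unfold the double integral so that $g'$ runs over $\Gamma_k\backslash G$ and $g$ runs over $G$. Then take $f=e^{-\kappa d(\cdot,g')}$ and $f=1_{g'B_r}$ respectively.
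\end{proof}

By (ii), the measures $\Theta_k$ are tight, and the normalized measure $\mu$ satisfies $\E[1/\mu(B_r)]\leq Cr^{-6}$. After passing to a subsequence, $\Theta_k$ converges to an $H$-invariant probability measure $\Theta$. Fatou's lemma gives
\begin{equation}\label{eq:density}
\limsup_{r\to0}r^{-6}\mu(\overline{B}_r)>0\qquad\text{$\Theta$-almost surely.}
\end{equation}

\begin{lem}\label{lem:drift}
There is a $G$-invariant probability measure $\Theta^*\ll\Theta$.
\end{lem}
\begin{proof}
Choose $g$ and $g'$ as in Lemma~\ref{lem:count}\,(iii), with $r=r_k$ tending to $0$ slowly. By (i), the probability that $g'\in gH$ tends to $0$. We discard this event and write $g'=g\exp(w_0)h$, where $h\in H$ and $0\neq w_0\in i\,\mathfrak{sl}(2,\mathbb{R})$ are small.

Choose $h_1$ uniformly from a fixed ball in $H$. Put $x=gh_1$ and $x'=g'h^{-1}h_1$. By (iii) and the $H$-invariance of $\mu_k$, the laws of $y_kx$ and $y_kx'$ are at most a constant times $\Theta_k$. We have $x'=x\exp(w)$, where
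\[
w=h_1^{-1}w_0h_1=i\begin{pmatrix}p&b\\c&-p\end{pmatrix}.
\]
Here $w\to0$. The ratio $\|w\|/|c|$ is bounded in probability, because $h_1$ is random and the adjoint representation of $H$ is irreducible.

Put $T=|c|^{-1/2}$, choose $s$ uniformly from $[0,T]$, and put $\tau=-s^2c\in[-1,1]$. Since
\[
u_{-s}wu_s=i\begin{pmatrix}p-sc&b+2sp-s^2c\\c&-p+sc\end{pmatrix},
\]
we have $x'u_s=xu_sv_\tau\cdot e$, where $e\to1$ in probability.

Although $T$ depends on $x$ and $x'$, the maximal ergodic theorem gives
\[
\E f(y_kxu_s)\leq C\|f\|_{L^2(\Theta_k)},\qquad\E f(y_kx'u_s)\leq C\|f\|_{L^2(\Theta_k)}
\]
for every $f\geq0$. Hence the law of $(y_kxu_s,\tau)$ has a subsequential limit, the law of a random pair $(y,\tau)$. Both $y$ and $yv_\tau$ have laws with $L^2$ densities with respect to $\Theta$, and $\tau\neq0$ almost surely.

Since $T\to\infty$, the law of $(y,\tau)$ is invariant under $\{u_s\}$ acting on the first coordinate. So is the law of $(yv_\tau,\tau)$, because $u_s$ and $v_\tau$ commute. In a unitary representation of $H$, a vector fixed by $\{u_s\}$ is fixed by $H$ (Moore's theorem; see \cite{Zim}). We apply this to the densities obtained by restricting $\tau$ to intervals. It follows that both joint laws are $H$-invariant.

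Therefore, for almost every $\tau$, the conditional law of $y$ is invariant under $H$ and $v_\tau Hv_\tau^{-1}$. These two groups generate $G$. Let $\Theta^*$ be the law of $y$.
\end{proof}

\subsection{Recurrence}

A manifold $N$ is \textit{recurrent} if its Brownian motion is recurrent. Equivalently, some sequence in the Sobolev space $H^1(N)$ converges locally to $1$ and has bounded Dirichlet energy.

\begin{prop}\label{prop:limit}
For $\Theta^*$-almost every $(\Gamma,\mu,\mathcal{E})$ the following hold.
\begin{itemize}
\item[(i)] The group $\Gamma$ is discrete, and $N=\Gamma\backslash\HH$ is a manifold. After passing to a subsequence and changing base frames, $\Gamma_k\to\Gamma$, and multiples of $\mu_k$ converge to $\mu$.
\item[(ii)] The Haar measure of $G$ is absolutely continuous with respect to $\mu$.
\item[(iii)] The manifold $N$ is recurrent.
\item[(iv)] If $\vol(N)=\infty$, there is a set $E\subset N$ of finite perimeter such that $E$ and $N\setminus E$ both have infinite volume.
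\end{itemize}
\end{prop}
\begin{proof}
The convergence in (i) holds at every point of the support of $\Theta$. By the Zassenhaus lemma, a non-discrete limit of discrete subgroups has abelian identity component. The Lie algebra of this component spans a complex line in $\mathfrak{sl}(2,\C)$. There is no $G$-invariant probability measure on the space of such lines, so $\Gamma$ is almost surely discrete. A discrete limit of groups acting freely acts freely.

By \eqref{eq:density} and $G$-invariance, $\mu$ has positive upper density at Haar-almost every point. This gives (ii).

The family $\mathcal{E}$ is a nested family of subsets of $N$ with perimeter at most $a$. It passes from $\emptyset$ to $N$ without jumps. For almost every $z\in N$, let $E_z$ be the member at which $z$ is swept. The $G$-invariance of $\Theta^*$ gives the mass transport principle (see \cite{BT}):
\[
\E\int_{\Gamma\backslash G}f(y,g)\,dg=\E\int_{\Gamma\backslash G}f(yg,g^{-1})\,dg
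\]
for $f\geq0$ with $f(y,\gamma g)=f(y,g)$ for $\gamma\in\Gamma$. One consequence will be used twice. If $\vol(N)=\infty$, a subset of $N$ defined invariantly from $y$ has zero or infinite volume almost surely.

Let $D\subset\HH$ be a ball about $o$. Let $f(y,g)$ be the perimeter in $D$ of the lift of $E_{go}$. Mass transport gives
\[
\E\int_N\Per(\widetilde{E}_z;D)\,dz\leq a\,\vol(D).
\]
Choose members $E'\subset E''$ whose lifts occupy proportions $\eta$ and $1-\eta$ of $D$. For $z\in E''\setminus E'$ the integrand has a positive lower bound, by the relative isoperimetric inequality. Hence $E''\setminus E'$ has finite volume. Its perimeter is at most $2a$.

Let $\varphi$ be the function obtained by averaging the indicator of this set over unit balls in $\HH$. Then $|\nabla\varphi|\leq C$ and $\int_N|\nabla\varphi|\leq Ca$. So $\varphi\in H^1(N)$ has bounded energy. Letting $D$ grow and $\eta\to0$ rapidly gives (iii).

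The sets $E''\setminus E'$ exhaust $N$. So either almost all $E_z$ have finite volume, or almost none do. In the first case $\{z:\vol(E_z)\leq1\}$ has volume $1$, which is impossible if $\vol(N)=\infty$. The same argument applies to the complements, and (iv) follows.
\end{proof}

We record the standard consequences of recurrence \cite{Sul}. Bounded subharmonic functions on $N$ are constant, the geodesic flow is conservative, and almost every point of $S^2$ is a conical limit point of $\Gamma$. Moreover, $A$ acts ergodically on $\Gamma\backslash G$. Indeed, by Hopf's argument \cite{Cou} an $A$-invariant function is invariant under both horospherical subgroups, and these generate $G$.

\section{Proof of the superrigidity}\label{sec:rigidity}

In this section and the next, we fix a triple satisfying Proposition~\ref{prop:limit}, and arrange that $\Gamma_k\to\Gamma$ and $\mu_k\to\mu$ up to scale. We also fix a non-principal ultrafilter, to which ``almost all $k$'' and limits in $k$ refer.

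Each $\gamma\in\Gamma$ is the limit of elements $\gamma_k\in\Gamma_k$. Since $\Gamma$ is discrete, these are unique for large $k$, and $(\gamma\gamma')_k=\gamma_k\gamma'_k$ for large $k$.

The limit set of $\Gamma$ is $S^2$. So we can choose loxodromic elements $\alpha,\beta\in\Gamma$ without a common fixed point, and $\delta\in\Gamma$ with $\tr^2\delta\notin\mathbb{R}$. Let $\Phi_k$ consist of the numbers
\[
\tr[\alpha_k,\beta_k]-2,\qquad\tr[\alpha_k^2,\beta_k^2]-2,\qquad\tr^2\delta_k-\overline{\tr^2\delta_k}
\]
and their complex conjugates. They are non-zero for large $k$.

We consider arbitrary absolute values on the abstract field $\C$. An archimedean one is normalized to have the form $|\sigma(z)|$ for a field embedding $\sigma\colon\C\to\C$.

\begin{dfn}
A sequence of absolute values $|\cdot|_k$ is \textit{admissible} if there are $\gamma\in\Gamma$, eigenvalues $\lambda_k$ of $\gamma_k$ or $\overline{\gamma}_k$, and a constant $C$ such that for almost all $k$
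\[
|\lambda_k|_k\geq2\quad\text{and}\quad|f|_k\geq|\lambda_k|_k^{-C}\ \text{ for all }f\in\Phi_k .
\]
\end{dfn}

No upper bound is imposed on any element of $\Gamma$.

\begin{thm}\label{thm:rigid}
Let $|\cdot|_k$ be admissible. Then $|\cdot|_k=|\sigma_k(\cdot)|$ is archimedean for almost all $k$. Each of the functions
\[
\gamma\mapsto\lim\sigma_k(\tr^2\gamma_k),\qquad\gamma\mapsto\lim\sigma_k\bigl(\overline{\tr^2\gamma_k}\bigr)
\]
on $\Gamma$ is equal to $\tr^2$ or to its complex conjugate.
\end{thm}

\subsection{The limit field}

Let $\sC$ be the ultrapower of $\C$, with the hyperreal-valued absolute value $|z|=(|z_k|_k)$. Choose $b_k\in G$ that conjugates $\alpha_k$ and $\beta_k$ to the forms
\[
\begin{pmatrix}*&1\\0&*\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}*&0\\ *&*\end{pmatrix}.
\]
Define $\rho_1,\rho_2\colon\Gamma\to\SL(2,\sC)$ by $\rho_1(\gamma)=(b_k\gamma_kb_k^{-1})$ and $\rho_2(\gamma)=(\overline{b_k\gamma_kb_k^{-1}})$.

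Let $\mathcal{O}$ be the set of $z\in\sC$ such that $|z|\leq|\lambda|$ for some eigenvalue $\lambda$ of some $\rho_i(\gamma)$. Taking powers shows that $\mathcal{O}$ is a ring, and it contains $z$ or $1/z$ for each $z\neq0$. Let $\mathfrak{m}$ be its maximal ideal. By admissibility, the elements of $(\Phi_k)$ are units of $\mathcal{O}$.

The entries of $\rho_i(\alpha)$ and $\rho_i(\beta)$ lie in $\mathcal{O}$. The trace form on the basis $1,\rho_i(\alpha),\rho_i(\beta),\rho_i(\alpha\beta)$ of the matrix algebra has determinant $-(\tr\rho_i[\alpha,\beta]-2)^2$, which is a unit. Hence all $\rho_i(\gamma)$ have entries in $\mathcal{O}$.

Let $K\subset\sC$ be the countable field generated by all these entries and eigenvalues. Choose absolute values $\epsilon_1>\epsilon_2>\cdots$ of eigenvalues, such that $\epsilon_1\leq1/2$, $\epsilon_{n+1}\leq\epsilon_n^2$, and $\mathfrak{m}=\{z:|z|<\epsilon_n\text{ for all }n\}$. From now on, sizes are measured on this scale. Thus a set is \textit{bounded} if its sizes are at most some $1/\epsilon_n$, and a sequence \textit{tends to $0$} if it is eventually below every $\epsilon_n$.

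Let $F$ be the completion of $(K\cap\mathcal{O})/(K\cap\mathfrak{m})$ with respect to the neighborhoods $\{|z|<\epsilon_n\}$. It is a Polish topological field, and each $\rho_i$ reduces to a representation over $F$. There are two cases.
\begin{itemize}
\item The $|\cdot|_k$ are archimedean and all eigenvalues have finite size. Then $z\mapsto\lim\sigma_k(z_k)$ identifies $F$ with a subfield of $\C$.
\item Otherwise the sets $\{z:|z|\leq j\epsilon_n\text{ for some }j\in\mathbb{N}\}$ in the archimedean case, or the balls in the non-archimedean case, form a basis of open subgroups. Then $F$ is totally disconnected.
\end{itemize}
By the definition of $\mathcal{O}$, at least one of $\rho_1$ and $\rho_2$ is unbounded.

We use the maximum norm on vectors and matrices. On $\PP(\sC)$ we use the chordal distance $d(z,z')=|\det(z,z')|/\|z\|\|z'\|$. For a matrix $g\in\SL(2,K)$, choose an entry of maximal size. Let $g^+\in\PP(K)$ be the direction of its column, and let $g^-\in\PP(K)$ be the kernel of its row. A direct computation gives
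\begin{equation}\label{eq:contract}
d(gz,g^+)\,d(z,g^-)\leq\|g\|^{-2},\qquad d(gz,gz')\leq4\|g\|^2d(z,z').
\end{equation}

A non-zero linear form $\ell$ on $(\sC)^n$ has a \textit{type}, namely the relation $|\ell(x)|\leq|\ell(x')|$ on $K^n$. Let $\mathcal{P}_n\subset\{0,1\}^{K^n\times K^n}$ be the set of types. It is closed, since an ultrapower is countably saturated. So it is a compact metrizable space, on which $\mathrm{GL}(n,K)$ acts by homeomorphisms. A point $z\in\PP(\sC)$ has the type of $\det(z,\cdot)$. All conditions on $\ell$ or $z$ below depend only on the type and are Borel.

\subsection{Boundary maps}

\begin{lem}\label{lem:boundary}
Suppose that $\rho=\rho_i$ is unbounded. Then there is a $\Gamma$-equivariant measurable map $\psi\colon S^2\to\PP(F)$ with the following properties.
\begin{itemize}
\item[(i)] We have $\psi(\xi)\neq\psi(\xi')$ for almost every $(\xi,\xi')$.
\item[(ii)] For almost every $\xi$, if $\gamma_jo\to\xi$ conically, then $\|\rho(\gamma_j)\|\to\infty$ and $\rho(\gamma_j)^+\to\psi(\xi)$.
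\end{itemize}
\end{lem}

Here and below, $(\gamma_j)$ denotes a sequence in $\Gamma$.

\begin{proof}
The action of $\Gamma$ on $S^2$ is amenable \cite{Zim}. So there is an equivariant measurable map $\Psi$ from $S^2$ to the probability measures on $\mathcal{P}_2$. For $p\in\HH$, let $m_p$ be the average of $\Psi$ with respect to the visual measure from $p$, and put $m=m_o$.

For a Borel set $I$, the function $p\mapsto m_p(I)$ is harmonic, and $m_{\gamma o}=\gamma m$. By Fatou's theorem, for almost every $\xi$ and every sequence $\gamma_jo\to\xi$ conically,
\begin{equation}\label{eq:fatou}
(\gamma_jsm)(I)\to\Psi(\xi)(I)\qquad\text{for all }s\in\Gamma.
\end{equation}
This holds simultaneously for countably many sets $I$. Almost every $\xi$ has such a sequence.

Let $I_n$ be the set of types of points $z$ with $d(z,z')\geq\epsilon_n$ for all $z'\in\PP(K)$. The union $I_\infty$ of these sets is $\Gamma$-invariant by \eqref{eq:contract}. Suppose that $\Psi(\xi)(I_n)=c>0$, and choose $n'$ with $m(I_\infty\setminus I_{n'})<c/2$. Fix $s\in\Gamma$. By \eqref{eq:fatou}, for large $j$ the matrix $\rho(\gamma_js)$ carries a point of $I_{n'}$ into $I_n$. Then $\|\rho(\gamma_js)\|^2\leq1/\epsilon_n\epsilon_{n'}$ by \eqref{eq:contract}. Comparing with $s=1$ gives $\|\rho(s)\|\leq2/\epsilon_n\epsilon_{n'}$. This contradicts the unboundedness of $\rho$.

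Thus $\Psi(\xi)(I_\infty)=0$. A type outside $I_\infty$ is approximated by points of $\PP(K)$, so it determines a point of $\PP(F)$. We may therefore regard $\Psi(\xi)$ and $m_p$ as measures on the Polish space $\PP(F)$. Then \eqref{eq:fatou} gives weak convergence.

We claim that $m$ has no atoms. The function $p\mapsto\sup_zm_p(\{z\})$ is bounded, subharmonic and $\Gamma$-invariant, so it is constant. Suppose that it is positive, and let $z$ be a heaviest atom of $m$. The maximum principle shows that $m_p(\{z\})$ is constant. Hence the orbit of $z$ consists of atoms of equal mass, and it is finite. If it has at least three points, then $\rho$ is finite over $F$, and so bounded. If it has at most two points, then $\tr\rho[\alpha^2,\beta^2]=2$ in $F$. Both are impossible.

Hence small balls have uniformly small $m$-measure. By \eqref{eq:contract}, for every $n$ the measure $gm$ gives mass close to $1$ to the $\epsilon_n$-ball about $g^+$, once $\|g\|$ is large enough.

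Suppose that $\|\rho(\gamma_j)\|$ is bounded along a subsequence. These matrices distort distances by a bounded factor. So the limit $\Psi(\xi)$ of $\gamma_jm$ gives mass less than $1/2$ to every sufficiently small ball. On the other hand, take $s$ with $\|\rho(s)\|$ very large. Along the subsequence, each $\gamma_jsm$ gives mass at least $3/4$ to a very small ball, and these measures also converge to $\Psi(\xi)$. This is a contradiction.

So $\|\rho(\gamma_j)\|\to\infty$. It follows that $\Psi(\xi)$ is a point mass $\psi(\xi)$, and that $\rho(\gamma_j)^+\to\psi(\xi)$. Finally (i) holds because $m$ has no atoms.
\end{proof}

We write $\psi_i$ for the map associated with $\rho_i$.

\subsection{Restriction to circles}

The next lemma is the only place in this section where the surfaces are used.

\begin{lem}\label{lem:circle}
Both $\rho_1$ and $\rho_2$ are unbounded. For almost every circle $C$ there is a unique $J(C)\in\PGL(2,F)$ such that $\psi_2=J(C)\circ\psi_1$ almost everywhere on $C$.
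\end{lem}
\begin{proof}
Let $\Gamma$ act on $K^4=K^2\otimes K^2$ by $\rho=\rho_1\otimes\rho_2$. For $g\in G$, define a linear form on $\C^2\otimes\C^2$ by
\[
\ell_{k,g}(x\otimes x')=\det\bigl((b_kg)^{-1}x,\ (\overline{b_kg})^{-1}x'\bigr).
\]
It depends only on the coset $gH$, since $H$ is real. It is also equivariant under $\Gamma_k$, which acts on $g$ by left translation and on the two factors by $b_k\gamma b_k^{-1}$ and its conjugate.

Fix a representing sequence for each element of $K^4$. Evaluating $|\ell_{k,g}|_k$ on the $k$-th terms gives a point of $\{0,1\}^{K^4\times K^4}$. The measure $\mu_k$ is carried by countably many cosets, so attaching this point to each coset lifts $\mu_k$ to a Radon measure on $G\times\{0,1\}^{K^4\times K^4}$.

The limit of the rescaled lifts is a measure on $G\times\mathcal{P}_4$ that projects to $\mu$. It is invariant under $\Gamma$ and $H$, as one checks on cylinder sets. We disintegrate it over $\mu$ and use Proposition~\ref{prop:limit}\,(ii). This gives probability measures $\nu_C$ on $\mathcal{P}_4$, defined for almost every oriented circle $C$, with $\nu_{\gamma C}=\gamma\nu_C$.

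For a form $\ell$, let $W(\ell)\subset F^4$ be the set of limits of vectors $x_n\in(K\cap\mathcal{O})^4$ with $|\ell(x_n)|/\|\ell\|\to0$. It is a proper linear subspace. By symmetry, we may assume that $\rho_1$ is unbounded. Put
\[
Z(\xi)=\begin{cases}\psi_1(\xi)\otimes\psi_2(\xi)&\text{if $\rho_2$ is unbounded,}\\ \psi_1(\xi)\otimes F^2&\text{if $\rho_2$ is bounded.}\end{cases}
\]
We claim that $Z(\xi)\subset W(\ell)$ for almost every $C$, for $\nu_C$-almost every $\ell$, and for almost every $\xi\in C$.

Suppose that $Z(\xi)\not\subset W(\ell)$ at a point $\xi$ satisfying Lemma~\ref{lem:boundary}\,(ii), and let $\gamma_jo\to\xi$ conically. If $\rho_2$ is unbounded, evaluate $\ell$ on the tensor product of the largest columns of $\rho_1(\gamma_j)$ and $\rho_2(\gamma_j)$. This gives
\[
\|\ell\circ\rho(\gamma_j)\|\geq\epsilon_n\|\rho_1(\gamma_j)\|\,\|\ell\|
\]
for some fixed $n$ and all large $j$. If $\rho_2$ is bounded, the same inequality follows by using the largest column of $\rho_1(\gamma_j)$ and a suitable fixed vector of the second factor. In either case $\|\ell\circ\rho(\gamma_j)\|>\|\ell\|$ for large $j$.

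If the claim fails, this happens at both endpoints $g0$ and $g\infty$ for a positive measure set of pairs $(g,\ell)$, where $\ell$ is distributed by $\nu_{g\widehat{\mathbb{R}}}$. Choose a relatively compact open set $\Omega\subset G$ that contains $g$ for a positive measure set of these pairs. In general, let $\mathrm{Min}(g,\ell)$ be the set of elements that minimize $\|\ell\circ\rho(\gamma)\|$ among the $\gamma\in\Gamma$ with $\gamma\Omega\cap gA\neq\emptyset$. For the above pairs it is finite and non-empty, since $\gamma=1$ competes and all but finitely many competitors have a larger value.

The set $\mathrm{Min}(g,\ell)$ is $A$-invariant and $\Gamma$-equivariant. Average the uniform measures on the finite non-empty sets $\mathrm{Min}(g,\ell)$ over $\ell$, and take the heaviest atoms. We obtain an equivariant map from a positive measure subset of $G/A$ to the finite non-empty subsets of $\Gamma$. This contradicts the conservativity of $A$ on $\Gamma\backslash G$, and proves the claim.

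By Lemma~\ref{lem:boundary}\,(i), $\psi_1$ separates almost every pair of points on almost every circle. If $\rho_2$ were bounded, the claim would give $W(\ell)=F^4$. So $\rho_2$ is unbounded, and $\psi_2$ separates almost every pair as well. A non-zero linear form vanishing on $W(\ell)$ is a bilinear form that vanishes on $(\psi_1(\xi),\psi_2(\xi))$ for almost every $\xi\in C$. It cannot have rank one, by the separation property. Hence it defines the projective map $J(C)$, which is determined by three generic points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The map $J$ is measurable, and $J(\gamma C)=\rho_2(\gamma)J(C)\rho_1(\gamma)^{-1}$. We write $J(g)=J(g\widehat{\mathbb{R}})$. Let $r_\theta\in G$ be the rotation through $\theta$ that fixes $0$ and $\infty$.

For each $\theta$ and almost every $g$, the map $J(gr_\theta)^{-1}J(g)$ fixes the distinct points $\psi_1(g0)$ and $\psi_1(g\infty)$. Its multiplier at the latter point is a function of $g$ that is invariant under $\Gamma$ and $A$. By ergodicity it is a constant $c(\theta)\in F^\times$. The chain rule shows that $c$ is a homomorphism on the circle group. It is measurable, and hence continuous.

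Suppose that $c$ is trivial. Then $J$ is invariant under $H$ and all $r_\theta$, which generate $G$. So $J$ is constant, and $\tr^2\rho_1(\delta)=\tr^2\rho_2(\delta)$ in $F$. This contradicts admissibility. Hence $c$ is non-trivial and $F$ is not totally disconnected. So the $|\cdot|_k$ are archimedean, $F=\C$, and $c$ has finite kernel.

Take generic points $\xi,z_1,z_2,z_3\in S^2$, and choose coordinates with $\psi_1(\xi)=\psi_2(\xi)=\infty$. Let $C_{ij}$ be the circle through $\xi,z_i,z_j$. Then $J(C_{ij})$ is an affine map, with slope $s_{ij}$ say. Put $d_{ij}=\psi_1(z_i)-\psi_1(z_j)$. We have
\[
d_{12}+d_{23}+d_{31}=0,\qquad s_{12}d_{12}+s_{23}d_{23}+s_{31}d_{31}=0 .
\]
The ratios of the $s_{ij}$ are the values of $c$ at the angles between the circles. They are different from $1$ almost everywhere. Hence
\[
\frac{d_{12}}{d_{31}}=\frac{s_{23}-s_{31}}{s_{12}-s_{23}}
\]
depends only on these angles. In other words, the cross-ratio of the $\psi_1$-images of four points is almost everywhere a $G$-invariant function of the four points.

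Therefore for each $g\in G$ there is a unique $\varphi(g)\in\PGL(2,\C)$ with $\psi_1\circ g=\varphi(g)\circ\psi_1$ almost everywhere. The map $\varphi$ is a measurable homomorphism that extends $\rho_1$. So it is continuous and non-trivial. Up to conjugation, it is the standard map or its complex conjugate. The same argument applies to $\rho_2$.
\end{proof}

\section{Bound of heights for traces}\label{sec:height}

We write $h$ for the absolute logarithmic Weil height. The next result supplies admissible sequences.

\begin{thm}[Breuillard~\cite{Bre}]\label{thm:gap}
There are $n_0\in\mathbb{N}$ and $h_0>0$ with the following property. If a finite set $S\subset\mathrm{GL}(2,\overline{\mathbb{Q}})$ contains $1$ and generates a group that is not virtually solvable, then some element of $S^{n_0}$ has an eigenvalue of height greater than $h_0$.
\end{thm}

\begin{prop}\label{prop:exact}
For every $\gamma\in\Gamma$, we have $\tr\gamma_k=\tr\gamma$ for almost all $k$.
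\end{prop}
\begin{proof}
Let $S\subset\Gamma$ be a finite set that contains $\{1,\alpha,\beta\}^{n_0}$, $\gamma$, $\delta$, $[\alpha,\beta]$ and $[\alpha^2,\beta^2]$. The lattice $\Gamma_k$ is conjugate into $\SL(2,\overline{\mathbb{Q}})$. Take a number field containing the eigenvalues of $s_k$ and $\overline{s}_k$ for all $s\in S$. Let $w_v$ be the usual weights of its places, so that the archimedean weights sum to $1$.

Let $t_v\geq0$ be the maximum of $\log|\lambda|_v$ over these eigenvalues, and put $h_k=\sum w_vt_v$. Theorem~\ref{thm:gap} gives $h_k\geq h_0$. Put
\[
e_v=\sum_{f\in\Phi_k}\log^+|1/f|_v+\begin{cases}1&\text{if $v$ is archimedean,}\\0&\text{otherwise.}\end{cases}
\]
The numbers $f$ are fixed integral Laurent polynomials in the eigenvalues. Since $h(1/f)=h(f)$, we have $\sum w_ve_v\leq Ch_k$ with $C$ independent of $k$. Call $v$ \textit{good} if $t_v>0$ and $e_v\leq2Ct_v$. The good places contribute at least $h_k/2$ to $\sum w_vt_v$.

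Every sequence of good places, extended to $\C$, gives an admissible sequence. Indeed, a non-archimedean absolute value can be raised to a large power. At an archimedean good place $t_v\geq1/2C$, so a fixed power of an element of $S$ has an eigenvalue of size at least $2$.

Fix $\eta>0$. By Theorem~\ref{thm:rigid}, the following holds for almost all $k$. Every good place is archimedean, and for each $s\in S$ it sends $\tr^2s_k$ and $\overline{\tr^2s_k}$ to points within $\eta$ of $\tr^2s$ or $\overline{\tr^2s}$. In particular $t_v$ is bounded at the good places. Hence $h_k$ is bounded, and the total weight of the good places is bounded below.

Thus $x_k=\tr^2\gamma_k$ has height at most a constant $h_1$, and a proportion at least $c>0$ of its conjugates lies in a disk of radius $\eta$. The constants $h_1$ and $c$ do not depend on small $\eta$. Let $n$ be the degree of $x_k$. The discriminant of its minimal polynomial is a non-zero integer. So if $cn\geq2$ and $2\eta<1$, then
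\[
0\leq n(n-1)(2h_1+\log2)+cn(cn-1)\log(2\eta).
\]
This is false for small $\eta$. Hence $n<2/c$. By Northcott's theorem, $x_k$ is constant for almost all $k$. Since $\gamma_k\to\gamma$, the assertion follows.
\end{proof}

\begin{cor}\label{cor:arith}
The following hold.
\begin{itemize}
\item[(i)] Every finitely generated non-elementary subgroup of $\Gamma$ has algebraic traces, and is conjugate into $\Gamma_k$ by $\gamma\mapsto\gamma_k$ for almost all $k$.
\item[(ii)] The lengths of the closed geodesics in $N$ have a positive lower bound.
\item[(iii)] The manifold $N$ has infinite volume. Every subgroup of $\Gamma$ that is the group of a surface of finite type and negative Euler characteristic, with the peripheral elements as its only parabolics, is quasi-Fuchsian.
\end{itemize}
\end{cor}
\begin{proof}
Part (i) holds because finitely many traces determine an irreducible representation of a finitely generated group.

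Suppose that some eigenvalue of an element of $\Gamma$ has absolute value different from $1$ at a place of $\overline{\mathbb{Q}}$. By Proposition~\ref{prop:exact}, this place gives a constant admissible sequence. Theorem~\ref{thm:rigid} now shows that the traces of $\Gamma$ are algebraic integers. It also shows that every embedding of $\mathbf{k}=\mathbb{Q}(\tr^2\gamma:\gamma\in\Gamma)$, other than the identity and complex conjugation, sends all $\tr^2\gamma$ into $[0,4]$. In particular these embeddings are real. So each embedding of the non-real field $\mathbb{Q}(\tr^2\delta)$ that is the identity extends to $\mathbf{k}$ in only one way. Hence $\mathbf{k}=\mathbb{Q}(\tr^2\delta)$ is a number field with exactly one complex place. The numbers $\tr^2\gamma$ are integers of $\mathbf{k}$ that are bounded at all real places, so they form a discrete subset of $\C$. This gives (ii).

Suppose that (iii) fails for $L=\Gamma$ or for a surface subgroup $L$. By (i) we may regard $L$ as a subgroup of $\Gamma_k$. It has finite index, or it is a virtual fiber group by the theorems of Thurston and Bonahon (see \cite{Can}). So a finite index subgroup $\Gamma'$ of $\Gamma_k$ normalizes a finite index subgroup $L'$ of $L$.

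The limit set of $L'$ is $S^2$, so its invariant trace field is not real and equals $\mathbf{k}$. The squares in $L'$ generate an order in a quaternion algebra over $\mathbf{k}$ that is ramified at all real places \cite[Chapters 3 and 8]{MR}. The group $\Gamma'$ normalizes this order. Hence $M_k$ is arithmetic, contrary to our assumption.
\end{proof}

\section{Volume and area of totally geodesic surfaces}\label{sec:final}

We have shown that $N$ has infinite volume and that its compact pieces occur exactly in $M_k$. It remains to contradict the bound on the genus. We use the following theorem.

\begin{thm}[Weidmann~\cite{Wei}]\label{thm:access}
Let a group of rank at most $r$ act minimally and without inversions on a tree. Suppose that the quotient graph of groups has no vertex of valence two whose group equals both edge groups. Suppose also that the pointwise stabilizer of every segment with more than $q$ edges has order at most $n$. Then the number of orbits of edges is bounded in terms of $r$, $q$ and $n$.
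\end{thm}

Let $N_0$ be the complement of standard cusp neighborhoods in $N$. By Corollary~\ref{cor:arith}\,(ii), its injectivity radius is bounded below.

\begin{lem}\label{lem:surface}
Almost surely $N_0$ contains a compact, properly embedded, two-sided incompressible surface whose group is quasi-Fuchsian.
\end{lem}
\begin{proof}
Take $E$ from Proposition~\ref{prop:limit}\,(iv), and let $\varphi$ be the average of its indicator over unit balls. The function $\varphi$ is Lipschitz, and $\int_N\varphi(1-\varphi)\leq C\,\Per(E)<\infty$ by the Poincar\'e inequality. Hence $\varphi<1/3$ or $\varphi>2/3$ at each point outside a compact subset of $N_0$.

Both inequalities hold on unbounded subsets of $N_0$. Indeed, the volume of the part of $E$ in the cusps is at most $\Per(E)$ plus the area of $E\cap\partial N_0$. So $E$ would have finite volume if $E\cap N_0$ did, and likewise for its complement.

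A regular level set of $\varphi$ near $1/2$ is therefore a compact surface in $N_0$ that separates two ends. It is non-zero in $H_2(N_0,\partial N_0)$. We perform compressions, boundary compressions, and compressions along annuli running to $\partial N_0$, for as long as possible. We obtain an essential component without accidental parabolics that is non-zero in homology. It has negative Euler characteristic since $N$ is hyperbolic. Corollary~\ref{cor:arith}\,(iii) applies to its group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are only countably many conjugacy classes of finitely generated non-elementary groups with algebraic traces. So we can fix a quasi-Fuchsian group $L$ and a number $R$ such that, with positive probability, $N_0$ contains a surface as in Lemma~\ref{lem:surface} that lies within distance $R$ of the base point and has group conjugate to $L$. By mass transport, we can fix a limit $N$ in which the set of base points with this property has infinite volume. Then $N_0$ contains such surfaces outside every compact set.

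Each rank two cusp of $N$ gives a different cusp of $M_k$, by Proposition~\ref{prop:exact}. Since $M_k$ has at most $2g_0$ cusps, $N$ has finitely many rank two cusps.

Let $Q$ be the convex core of $L\backslash\HH$. Choose $\eta>0$ so small that, wherever a primitive parabolic of $L$ has horospherical length at most $\eta$, the set $Q$ is a slab between two parallel vertical planes. We can also arrange that the remaining compact part of $Q$ has the following property under any locally isometric map to a hyperbolic manifold that is injective on $L$. It avoids those horoballs in the cusps whose shortest translation has length $\eta$. This is possible because a non-elementary group moves each point of that compact part a bounded distance, so the Margulis lemma bounds its depth in the thin part. Fix an integer $n$ with $n\eta>2\pi$. The constants $\eta$ and $n$ depend only on $L$.

Given $m$, choose $m$ surfaces $\Sigma_1,\dots,\Sigma_m$ as above, far from each other and from the rank two cusps of $N$. The corresponding immersed copies $Q_1,\dots,Q_m$ of $Q$ have disjoint images. By geometric convergence and Corollary~\ref{cor:arith}\,(i), for a suitable large $k$ we find the same configuration in $M_k$. It consists of disjoint embedded surfaces $\Sigma_i$ with groups conjugate to $L$, and immersed isometric copies $Q_i$ of $Q$ with disjoint images. The cusps of $N$ that are involved have rank one. So for large $k$, all the boundary curves of the $\Sigma_i$ have the shortest slopes of their cusps in $M_k$.

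In each cusp of $M_k$ that meets some $\Sigma_i$, remove the horoball at whose boundary this slope has length $\eta$. Fill in an orbifold solid torus whose meridian is $n$ times the slope. By the $2\pi$ construction of Gromov and Thurston (see \cite{BH}), the metric extends to a negatively curved metric on the resulting orbifold $X$, and the meridian disks are totally geodesic. If the $\Sigma_i$ are closed, then $X=M_k$. The group $\pi_1(X)$ is a quotient of $\pi_1(M_k)$, so it has rank at most $2g_0$. Its finite subgroups have order at most $n$.

Each $\Sigma_i$ extends by meridian disks to a closed 2-orbifold $\widehat{\Sigma}_i$. Each slab extends to the region between two meridian disks. So $Q_i$ extends to a compact, locally convex, immersed orbifold $\widehat{Q}_i$ with the same group as $\widehat{\Sigma}_i$. In particular, $\widehat{\Sigma}_i$ is $\pi_1$-injective. The images of the $\widehat{Q}_i$ are disjoint. Each $\widehat{Q}_i$ covers a non-singular point of $X$ at most $q$ times, where $q$ depends only on $L$. For the compact part of $Q$ this follows from the lower bound on the injectivity radius outside the removed horoballs. The slabs are finite in number, and for large $k$ each of them is embedded in its solid torus.

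Consider the action of $\pi_1(X)$ on the tree dual to the lifts of $\widehat{\Sigma}_1\cup\dots\cup\widehat{\Sigma}_m$. If an element of infinite order fixes an edge, its axis lies in the corresponding lift of some $\widehat{Q}_i$. So such an element fixes at most $q$ edges. An edge group is word hyperbolic, so its torsion subgroups are finite. Hence the pointwise stabilizer of a segment with more than $q$ edges has order at most $n$.

The action is minimal, since an incompressible closed 2-orbifold does not bound a region with the same fundamental group. Suppose that a vertex of valence two has the same group as both its edges. The two edges cannot come from different surfaces, as the $\widehat{Q}_i$ have disjoint images. They cannot come from the same surface either, since its group would then be normal in $\pi_1(X)$ and some element of it would fix infinitely many edges.

Theorem~\ref{thm:access} now bounds $m$ in terms of $g_0$ and $L$. But $m$ was arbitrary. This contradiction completes the proof.
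\end{proof}

\end{document}
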